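\documentclass[reqno, 12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsthm, amsmath, amsfonts, amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ld}{\lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\avg}[1]{\underset{#1}{\operatorname{Avg}}\,}
\newcommand{\nms}[1]{\| #1 \|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Vinogradov's mean value theorem with one logarithm]{Vinogradov's mean value theorem with a single logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
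We show that Weyl sums of every degree $k$ satisfy a weak type estimate with no loss at the critical exponent $k(k+1)$.
It follows that the critical Vinogradov system has $O_k(X^{k(k+1)/2}\log X)$ solutions. For $k \geq 3$ no bound with a
power of $\log X$ was known. The proof goes through an endpoint decoupling inequality over $\Q_p$ and does not use
earlier proofs of the mean value theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}
Given integers $k, X \geq 2$ and complex weights $w_n$ with $|w_n| \leq 1$, let
\begin{align*}
S(\alpha; X) := \sum_{n = 1}^{X}w_n e(\alpha_1 n + \alpha_2 n^2 + \cdots + \alpha_k n^k), \qquad \alpha \in [0, 1]^k,
\end{align*}
with $e(z) = e^{2\pi i z}$. When every $w_n$ equals $1$, write $J_{t, k}(X) := \int_{[0, 1]^k}|S(\alpha; X)|^{2t}\, d\alpha$.
If $t$ is an integer, this counts the solutions of
\begin{align}\label{system}
n_1^j + \cdots + n_t^j = n_{t + 1}^j + \cdots + n_{2t}^j \qquad (1 \leq j \leq k)
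\end{align}
in integers $1 \leq n_i \leq X$. The critical value of $t$ is
$$s := \frac{k(k + 1)}{2}.$$

Wooley \cite{cubic} for $k = 3$, and Bourgain, Demeter and Guth \cite{bdg} for all $k$, proved that
$J_{s, k}(X) \lsm_{\vep} X^{s + \vep}$. Other proofs are in \cite{nested, glyzk}. These arguments leave open whether
$X^{\vep}$ can be replaced by a power of $\log X$ when $k \geq 3$. We show that it can, and that the first power is enough.

\begin{thm}\label{main}
For every $k \geq 2$ there is a constant $C_k$ such that for all $V > 0$,
\begin{align}\label{weak}
|\{\alpha \in [0, 1]^k : |S(\alpha; X)| > V\}| \leq C_k \frac{X^{s - 1}}{V^{2s}}\sum_{n = 1}^{X}|w_n|^2.
\end{align}
Moreover,
\begin{align}\label{logbound}
J_{s, k}(X) \leq C_k X^{s}\log X.
\end{align}
\end{thm}

Earlier bounds of this strength concern degree two. There $J_{3, 2}(X)$ has order $X^3\log X$ \cite{blomerbrudern}, so
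\eqref{logbound} is sharp for $k = 2$. The first effective bounds for decoupling for the parabola are due to Li \cite{li}.
Guth, Maldague and Wang \cite{gmw} reduced the loss at $L^6$ to a power of a logarithm, and Guo, Li and Yung \cite{gly} lowered the
power for exponential sums by working over $\Q_p$. The sharp discrete restriction estimate for the parabola has recently been found
by Li and Yung \cite{liyung} and by Deng, Fan, Guo, Guo and Luo (see the account in \cite{du}). Weak type bounds at $L^6$
also appear in the work of Du \cite{du} on the parabola and of Xie and Zhang \cite{xiezhang} on circles.

In higher degree, the best bound at the critical exponent that we know of is due to Schippa \cite{schippa}. It is for $k = 3$ and loses
$\exp(O(\log X/\log\log X))$. The factor $X^{\vep}$ was known to be unnecessary for $t > s$
(see \cite{bdg, nested}) and for $t \leq k + 1$ when $k \geq 3$ \cite{vaughanwooley}. Integrating \eqref{weak} gives
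$J_{t, k}(X) \lsm_t X^t + X^{2t - s}$ for every positive real $t \neq s$.

For unit weights, \eqref{weak} has the right order when $V$ is a small multiple of $X^{1/2}$ or of $X$, and
$J_{s, k}(X) \geq X^s$. Thus Theorem \ref{main} determines the critical mean value to within one logarithm.
For $k \geq 3$ it is expected that $J_{s, k}(X) \lsm X^s$. We do not prove this, and we do not estimate the growth of $C_k$.

We deduce Theorem \ref{main} from a decoupling inequality. Let $p > k$ be a prime and let
$\gamma(t) := (t, t^2/2!, \ldots, t^k/k!)$ for $t \in \Z_p$. For an integer $b \geq 0$, let $\I_b$ be the partition of $\Z_p$ into the $p^b$ cosets
of $p^b\Z_p$. We call these cosets arcs. To the arc $I = c + p^b\Z_p$ we attach the box
$$\theta_I := \gamma(c) + \sum_{j = 1}^{k}p^{jb}\Z_p\,\gamma^{(j)}(c) \subset \Q_p^k.$$

\begin{thm}\label{dec}
Let $k \geq 1$, $B \geq 0$, and let $p > (2k)^{k(k + 1)}$ be prime. For each $J \in \I_B$ let $f_J$ be a locally constant, compactly supported function on
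$\Q_p^k$ with Fourier support in $\theta_J$ and $|f_J| \leq 1$. Then $F := p^{-B/2}\sum_{J}f_J$ satisfies
\begin{align*}
|\{x \in \Q_p^k : |F(x)| > \ld\}| \leq C_{k, p}\,\ld^{-2s}\nms{F}_2^2
\end{align*}
for all $\ld > 0$.
\end{thm}

The plan of the proof is taken from Li's paper \cite{li} and its appendix by Bourgain and Li. To count additive relations among
lattice points on a circle, they avoid the critical exponent, where the decoupling constant was poor. They prove a better bound at a nearby
exponent, carry it to a new curve by the iteration of Pramanik and Seeger \cite{ps} while counting the steps, and return to the critical
exponent only at the end. (The moment curve is named in \cite{li} as a motivation, but it is not treated there.)
We carry a supercritical inequality in degree $k - 1$ to a cone by the same kind of iteration. In degree $k$ we then work only with the
subcritical exponents $2s - 1$ and $2s - \frac{1}{2}$. The gap between these two exponents pays for the return to $2s$.

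The absence of any loss in \eqref{weak} also has a consequence for individual Weyl sums.
\begin{thm}\label{metric}
Let $k \geq 2$, and let $(w_n)_{n \geq 1}$ satisfy $|w_n| \leq 1$. Let $\omega$ be a positive nondecreasing function on $[0, \infty)$ with
$\sum_{m \geq 1}\omega(m)^{-k(k + 1)} < \infty$. Then for almost every $\alpha \in [0, 1]^k$ we have
$S(\alpha; X) = o(X^{1/2}\omega(\log X))$ as $X \rightarrow \infty$.
\end{thm}
For $k = 2$ and unit weights this is due to Fedotov and Klopp \cite{fk}, who showed that the condition on $\omega$ is then necessary.

\subsection*{Organization of the paper}
Section \ref{planks} describes the planks dual to the boxes $\theta_I$. Section \ref{basic} contains rescaling, a multilinear
estimate, and decoupling for the cone. In Section \ref{highlow} we bound level sets with a small loss. Section \ref{inflation}
confines that loss to a short range of scales, and Section \ref{induction} completes the proof of Theorem \ref{dec}.
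Theorems \ref{main} and \ref{metric} are derived in the appendix.

Several of the tools are borrowed. The high-low method goes back to \cite{gsw, gmw}. It has been used for the moment curve
in \cite{gm, jeongoh}, and together with decoupling for cones in \cite{ggw}. The broad-narrow argument is from \cite{bg},
and the sparse subset in Section \ref{inflation} is modeled on Tao's $\vep$-removal lemma \cite{tao}.
The following two steps are, to our knowledge, new.
\begin{itemize}
\item In Lemma \ref{hl} we apply the high-low method to a concave function of $|F_I|^2$, where $F_I$ is the part of $F$ belonging to an arc $I$.
Concavity bounds the low part by the same expression at the next scale. As a result only one cone appears, and only a subcritical moment of $F_I$ is needed.
\item In Proposition \ref{inflate} we follow the planks through a level set from each scale to the next with constant exactly $1$.
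Two planks can merge for a linear reason, which Parseval's identity accounts for, or near a root of a polynomial, which is rare.
\end{itemize}

\subsection*{Notation}
Implied constants in $\lsm$ and $O(\cdot)$ may depend on $k$ and $p$. Any other dependence is shown by a subscript.
We write $|\cdot|_p$ for the $p$-adic absolute value and put $D_n := (p^{-n}\Z_p)^k$. Haar measure is normalized by $|D_0| = 1$.
For $z \in \Q_p$ let $\{z\}$ be the element of $\Z[1/p] \cap [0, 1)$ with $z - \{z\} \in \Z_p$, and let $\chi(z) := e(\{z\})$.
Fourier inversion reads $f(x) = \int \widehat{f}(\xi)\chi(x \cdot \xi)\, d\xi$.
A test function is a locally constant function with compact support. The symbol $\operatorname{Avg}$ denotes the average over a finite set.

The children of $I \in \I_b$ are the $p$ arcs of $\I_{b + 1}$ inside $I$, and $I'$ always denotes a child of $I$.
For $k \geq 2$ we fix the exponents
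\begin{align*}
\rho := 2s - 1, \qquad q := 2s - \tfrac{1}{2}, \qquad r := \rho - k, \qquad a := \rho/r.
\end{align*}
Since $\rho - 2k = k^2 - k - 1 \geq 1$, they satisfy
\begin{align}\label{exponents}
r > 2(s - k), \qquad 1 < a < q/r < 2, \qquad 2 - a \geq 1/r.
\end{align}
The exponent dual to $a$ is $\rho/k$. Note also that $s - k$ is the critical value in degree $k - 1$.

\section{Properties of planks}\label{planks}
\subsection{The groups $T_I$ and $T_I^+$}
To $y \in \Q_p^k$ we attach the polynomial $P_y(t) := y \cdot \gamma(t)$. For $I \in \I_b$ and $c \in I$, let
\begin{align*}
T_I := \{y \in \Q_p^k : |P_y^{(j)}(c)|_p \leq p^{jb} \text{ for } 1 \leq j \leq k\}.
\end{align*}
Because $p > k$, Taylor's formula shows that this group does not depend on $c \in I$. The map $y \mapsto (P_y^{(j)}(c))_{j}$
is unipotent with entries in $\Z_p$. Hence
\begin{align}\label{sizes}
|T_I| = p^{sb}, \qquad D_b \subset T_I \subset D_{kb}.
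\end{align}
Cosets of $T_I$ are called $I$-planks. With $e_1 = (1, 0, \ldots, 0)$, put
$$T_I^+ := T_I + p^{-b - 1}\Z_p e_1.$$
This group is defined by the same inequalities as $T_I$, except that the first is relaxed to $|P_y'(c)|_p \leq p^{b + 1}$.
It contains $T_I$ with index $p$, and $T_I^+ \subset T_{I'}$ for every child $I'$.

A test function $f$ is \emph{adapted to $I$} if its Fourier support lies in $\theta_I$. The annihilator of $T_I$ is
$\theta_I - \gamma(c)$, so this is equivalent to
\begin{align}\label{adapted}
f(x + y) = \chi(P_y(c))f(x) \qquad (x \in \Q_p^k,\ y \in T_I,\ c \in I).
\end{align}
In that case $|f|$ is constant on each $I$-plank $T$, and we denote its value by $|f(T)|$.
Multiplying $f$ by a $T_I$-invariant function leaves it adapted to $I$. A function adapted to $I$ is also adapted to every arc containing $I$.

A \emph{family of depth $B$} is a collection $f = (f_J)_{J \in \I_B}$ with $f_J$ adapted to $J$. It is \emph{normalized} if $|f_J| \leq 1$ for all $J$.
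For $I \in \I_b$ with $b \leq B$, we use two normalizations of the sum over $I$:
\begin{align*}
F_I := p^{-(B - b)/2}\sum_{J \subset I}f_J, \qquad M_I f := \avg{J \subset I}f_J.
\end{align*}
Both are adapted to $I$. We drop the subscript when $I = \Z_p$. The letter $F$ always refers to the family called $f$. Observe that
\begin{align}\label{split}
F = p^{b/2}\avg{I \in \I_b}F_I.
\end{align}

\subsection{Orthogonality and merging of planks}
Let $\E_b$ be the operator that averages a function over translations by $p^{-b - 1}\Z_p e_1$.
It is the Fourier projection to $\{\xi : \xi_1 \in p^{b + 1}\Z_p\}$.

\begin{lemma}\label{orth}
Let $f$ be a family of depth $B$, and let $I \in \I_b$ with $b < B$. Then for every $x$,
\begin{align}
\E_b(|F_I|^2)(x) &= \avg{I'}|F_{I'}(x)|^2,\label{orth1}\\
\sum_{T \subset x + T_I^+}|M_I f(T)|^2 &= \avg{I'}|M_{I'}f(x)|^2,\label{orth2}
\end{align}
where the sum is over $I$-planks. Moreover, for $0 \leq b \leq B$,
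\begin{align}\label{orth3}
\avg{I \in \I_b}\nms{F_I}_2^2 = \nms{F}_2^2.
\end{align}
\end{lemma}
\begin{proof}
Choose $c_{I'} \in I'$. For $z \in p^{-b - 1}\Z_p$, \eqref{adapted} gives
$$F_I(x + ze_1) = p^{-1/2}\sum_{I'}\chi(zc_{I'})F_{I'}(x).$$
The $p$ characters $z \mapsto \chi(zc_{I'})$ are distinct, so Parseval's identity gives \eqref{orth1}.
The left side of \eqref{orth2} is $p\,\E_b(|M_I f|^2)(x)$, so \eqref{orth2} is \eqref{orth1} in the other normalization.
Integrating \eqref{orth1} gives \eqref{orth3}.
\end{proof}

Two $I$-planks may lie in one $I'$-plank without lying in one coset of $T_I^+$. For a fixed displacement this happens for very few arcs.

\begin{lemma}\label{roots}
Fix $y \in \Q_p^k$ and $b \geq 0$. At most $k - 1$ arcs $I \in \I_b$ have a child $I'$ with $y \in T_{I'} \setminus T_I^+$.
\end{lemma}
\begin{proof}
Let $I$ and $I'$ be such arcs, let $c \in I'$, and put $Q := P_y'$. Then $|Q(c)|_p \leq p^{b + 1}$. Since $y \notin T_I^+$, there is an $m \geq 1$ with
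$|Q^{(m)}(c)|_p \geq p^{(m + 1)b + 1}$. In particular $Q$ is not constant. Let $d$ be the distance from $c$ to the nearest
root of $Q$ in an algebraic closure of $\Q_p$. If $d > 0$, then $Q^{(m)}(c)/Q(c)$ is a sum of products of $m$ factors $(c - z)^{-1}$ with $Q(z) = 0$.
Therefore
$$p^{(m + 1)b + 1} \leq p^{b + 1}d^{-m}.$$
So $d \leq p^{-b}$ in all cases. Each of the at most $k - 1$ roots lies within $p^{-b}$ of at most one arc of $\I_b$.
\end{proof}

\section{Basic tools}\label{basic}
\subsection{Rescaling}
Given $I \in \I_b$, choose $c \in I$ and define the linear map $L_I x := (p^{jb}P_x^{(j)}(c))_{j = 1}^{k}$. It divides measures by $p^{sb}$.
For an arc $J \subset I$, define the arc $J^{\circ}$ by $J = c + p^b J^{\circ}$.

\begin{lemma}\label{rescale}
We have $L_I T_J = T_{J^{\circ}}$ and $\theta_J = \gamma(c) + L_I^{t}\theta_{J^{\circ}}$. If $f$ is adapted to $J$, then the function $f^{\circ}$ defined by
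$f^{\circ}(L_I x) = \chi(-P_x(c))f(x)$ is adapted to $J^{\circ}$.
\end{lemma}
\begin{proof}
By Taylor's formula, $P_{L_I x}(u) = P_x(c + p^b u) - P_x(c)$. Equivalently, $\gamma(c + p^b u) = \gamma(c) + L_I^t\gamma(u)$.
These identities and their derivatives in $u$ give the first two claims. The third follows from \eqref{adapted}.
\end{proof}

Thus the members of a family of depth $B$ that lie in $I$ become a family of depth $B - b$.
The moduli of $F_J$ and $M_J f$ for $J \subset I$ are changed only by the substitution $L_I$, so all their integrals are multiplied by the same factor.
We call this operation rescaling $I$.

\subsection{Multilinearization}
From now on $k \geq 2$ and $p > (2k)^{2s}$.

\begin{lemma}\label{multi}
Let $g$ be a family of depth $b$. For an arc $I$ of level at most $b$, let $W_I := \operatorname{Avg}_{J \subset I}|g_J|^a$, where $J$ runs over $\I_b$.
Then for every $x \in \Q_p^k$,
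\begin{align}\label{local}
\int_{x + D_b}|Mg|^{\rho} \lsm \avg{J \in \I_b}|g_J(x)|^{\rho},
\end{align}
and for every $\kappa \geq 0$,
\begin{align}\label{global}
\int_{|Mg| > \kappa}|Mg|^{\rho} \lsm \sum_{i = 0}^{b}2^{-i}p^{-si - k(b - i)}\avg{I \in \I_i}\int_{W_I > \kappa^a}W_I^{r}.
\end{align}
\end{lemma}
\begin{proof}
Write $M_I$ for $M_I g$. For $I \in \I_b$ let $R_I := |g_I|^{\rho}$. For $I \in \I_i$ with $i < b$ let
$$R_I := 2^{\rho}\sum_{I_1, \ldots, I_k}\prod_{l = 1}^{k}|M_{I_l}|^{\rho/k},$$
where the sum is over $k$-tuples of distinct children of $I$.

Fix a point at which $|M| > \kappa$. Call an arc $I$ of level less than $b$ narrow if $|M_I| \leq (2k/p)\max_{I'}|M_{I'}|$ at this point.
Suppose that $I$ is not narrow, and list the numbers $|M_{I'}|$ as $m_1 \geq \cdots \geq m_p$. Then
$|M_I| \leq (k/p)m_1 + m_k \leq |M_I|/2 + m_k$, and so $|M_I|^{\rho} \leq R_I$.
Start from $\Z_p$ and pass to a child with the largest $|M_{I'}|$ as long as the current arc is narrow. We stop at some $I \in \I_i$, $i \leq b$, with
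$$|M| \leq (2k/p)^i|M_I|, \qquad |M_I|^{\rho} \leq R_I, \qquad W_I \geq |M_I|^a > \kappa^a.$$
Since $\rho - s - 1 \geq 1$, our assumption on $p$ gives $p(2k/p)^{\rho} \leq p^{-s}/2$. Hence
\begin{align}\label{pointwise}
|M|^{\rho}1_{|M| > \kappa} \leq \sum_{i = 0}^{b}2^{-i}p^{-si}\avg{I \in \I_i}R_I 1_{W_I > \kappa^a}.
\end{align}

For $I \in \I_i$ let $G_I := L_I^{-1}D_{b - i}$. This group contains $D_b$ and has measure $p^{si + k(b - i)}$.
By Lemma \ref{rescale} and \eqref{sizes}, it lies in $T_J$ for each $J \in \I_b$ with $J \subset I$. So $W_I$ is $G_I$-invariant. We claim that
\begin{align}\label{hy}
\frac{1}{|G_I|}\int_{x + G_I}R_I \lsm p^{-k(b - i)}W_I(x)^r.
\end{align}
For $i = b$ the two sides are equal. For $i < b$ we rescale $I$, and so may assume that $i = 0$ and $b \geq 1$.
Fix distinct children $I_1, \ldots, I_k$ of $\Z_p$ and points $c_J \in J$. For $y \in D_b$,
$$\prod_{l = 1}^{k}M_{I_l}(x + y) = p^{k(1 - b)}\sum_{J_1 \subset I_1, \ldots, J_k \subset I_k}\Big(\prod_{l = 1}^{k}g_{J_l}(x)\Big)\chi\Big(y \cdot \sum_{l = 1}^{k}\gamma(c_{J_l})\Big).$$
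The characters of $D_b$ in this sum are distinct, as in Linnik's lemma. Indeed, suppose that $c_l, \tilde{c}_l \in I_l$ and
$\sum_l\gamma(c_l) \equiv \sum_l\gamma(\tilde{c}_l)$ modulo $p^b$. Newton's identities give $\prod_l(t - c_l) \equiv \prod_l(t - \tilde{c}_l)$ modulo $p^b$.
At $t = c_l$ every factor on the right other than $c_l - \tilde{c}_l$ is a unit, so $c_l \equiv \tilde{c}_l$ modulo $p^b$.
We may therefore use the Hausdorff--Young inequality, as in the restriction theory of curves (see \cite{christ}). It gives
\begin{align*}
\frac{1}{|D_b|}\int_{x + D_b}\prod_{l = 1}^{k}|M_{I_l}|^{\rho/k} \leq p^{\rho(1 - b)}\prod_{l = 1}^{k}\Big(\sum_{J \subset I_l}|g_J(x)|^a\Big)^{r/k}
\leq p^{\rho(1 - b)}p^{br}W_{\Z_p}(x)^r.
\end{align*}
Since $\rho - r = k$, this proves \eqref{hy}.

Integrating \eqref{pointwise} over $\Q_p^k$ and using \eqref{hy} on each coset of $G_I$ gives \eqref{global}.
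For \eqref{local}, take $\kappa = 0$, integrate \eqref{pointwise} over $x + D_b$, and enlarge the domain to $x + G_I$ in the term belonging to $I$.
The result is $\lsm \sum_i 2^{-i}\operatorname{Avg}_{I \in \I_i}W_I(x)^r$, and $W_I^r \leq \operatorname{Avg}_{J \subset I}|g_J|^{\rho}$ by Jensen's inequality.
\end{proof}

\subsection{Decoupling for the cone}
In this subsection and in Section \ref{highlow} we assume that \emph{Theorem \ref{dec} holds in degree $k - 1$} for our prime $p$.
The exponent $r$ is supercritical in that degree, and so the weak type bound gives a strong one.

\begin{lemma}\label{super}
If $g$ is a family of depth $b$ on $\Q_p^{k - 1}$ for the curve of degree $k - 1$, then
$$\nms{Mg}_r^r \lsm p^{-(s - k)b}\avg{J \in \I_b}\nms{g_J}_r^r.$$
\end{lemma}
\begin{proof}
Put $\sigma := s - k$ and choose $\eta > 0$ with $2\sigma(1 + \eta) < r$. For $\mu \in 2^{\Z}$ let $g_J^{\mu} := g_J 1_{\mu \leq |g_J| < 2\mu}$
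and $m_{\mu} := \operatorname{Avg}_J|\supp g_J^{\mu}|$. Theorem \ref{dec} for the family $g^{\mu}/(2\mu)$, together with \eqref{orth3}, gives
$$|\{|Mg^{\mu}| > v\}| \lsm p^{-\sigma b}(\mu/v)^{2\sigma}m_{\mu} \qquad (v > 0).$$
The pieces with $\mu \leq v/4$ together contribute at most $v/2$ to $|Mg|$. So wherever $|Mg| > v$, there is a $\mu > v/4$ with
$|Mg^{\mu}| \gtrsim v(v/\mu)^{\eta}$. Therefore
$$|\{|Mg| > v\}| \lsm p^{-\sigma b}\sum_{\mu > v/4}(\mu/v)^{2\sigma(1 + \eta)}m_{\mu}.$$
Integrating against $v^{r - 1}\, dv$ gives $\nms{Mg}_r^r \lsm p^{-\sigma b}\sum_{\mu}\mu^r m_{\mu}$, as required.
\end{proof}

Let $\vartheta_I \subset \Q_p^{k - 1}$ be the box attached to $I$ in degree $k - 1$, and let
$$\Gamma_I := \{(h, h\zeta) : |h|_p = 1,\ \zeta \in \vartheta_I\} \subset \Q_p^k.$$
The derivative $\gamma'$ consists of the coordinate $1$ followed by the curve of degree $k - 1$. It follows that for $I \in \I_b$ and $c \in I$,
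\begin{align}\label{conebox}
\{\xi \in \theta_I - \gamma(c) : |\xi_1|_p = p^{-b}\} = p^b\Gamma_I.
\end{align}
The next lemma is the Pramanik--Seeger iteration with the steps counted. Real versions with an $\vep$-loss are in \cite{bd, bghs}.

\begin{lemma}\label{cone}
For $I \in \I_b$, let $\phi_I$ be a test function with Fourier support in $\Gamma_I$. Then
$$\nms{\avg{I \in \I_b}\phi_I}_r^r \lsm \exp(O(\sqrt{b}))\,p^{-(s - k)b}\avg{I \in \I_b}\nms{\phi_I}_r^r.$$
The same holds with $p^b\Gamma_I$ in place of $\Gamma_I$.
\end{lemma}
\begin{proof}
The second statement follows from the first by dilation. We may assume that $b \geq 1$. Let $m := \lceil\sqrt{b}\rceil$.
Split each $\phi_I$ according to the class of $\xi_1$ modulo $p^{(k - 1)m}$. Each of these Fourier projections is an average of translates with unimodular coefficients,
and so is a contraction on $L^r$. At the cost of a factor $p^{(k - 1)mr}$ we may keep only one class. After dilating by a unit, we may assume that
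$\phi_I$ has Fourier support in
$$\Gamma_I^{*} := \{(h, h\zeta) : h \in 1 + p^{(k - 1)m}\Z_p,\ \zeta \in \vartheta_I\}.$$
For an arc $K$ of level at most $b$, the function $\phi_K := \operatorname{Avg}_{I \subset K}\phi_I$ has Fourier support in $\Gamma_K^*$.

We claim that if $K \in \I_i$ and $n \leq \min(m, b - i)$, then
\begin{align}\label{psstep}
\nms{\phi_K}_r^r \leq Cp^{-(s - k)n}\avg{J \in \I_{i + n},\, J \subset K}\nms{\phi_J}_r^r,
\end{align}
where $C$ is the constant in Lemma \ref{super}. By Lemma \ref{rescale} in degree $k - 1$, there is an invertible affine map $\zeta \mapsto \zeta_0 + A\zeta$
taking $\vartheta_{J^{\circ}}$ onto $\vartheta_J$ for all $J \subset K$. The linear map $(h, \zeta) \mapsto (h, h\zeta_0 + A\zeta)$
takes $\Gamma_{J^{\circ}}^*$ onto $\Gamma_J^*$. So it is enough to treat $K = \Z_p$.
For $J \in \I_n$ the box $\vartheta_J$ lies in $\Z_p^{k - 1}$ and is invariant under translation by $p^{(k - 1)m}\Z_p^{k - 1}$.
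Hence $\Gamma_J^* \subset \Q_p \times \vartheta_J$. Applying Lemma \ref{super} for each fixed $x_1$ and integrating in $x_1$ proves \eqref{psstep}.

We reach level $b$ after $\lceil b/m\rceil$ applications of \eqref{psstep}. The total loss is $p^{(k - 1)mr}C^{\lceil b/m\rceil} = \exp(O(\sqrt{b}))$.
\end{proof}

\section{The high-low estimate}\label{highlow}
Let $\Lambda_B$ be the smallest constant such that $\nms{F}_q^q \leq \Lambda_B\nms{F}_2^2$ for all normalized families of depth at most $B$.
It is finite because $|F| \leq p^{B/2}$. By rescaling and \eqref{orth3}, a normalized family of depth $B$ satisfies
\begin{align}\label{lambda}
\avg{I \in \I_b}\nms{F_I}_q^q \leq \Lambda_B\nms{F}_2^2 \qquad (0 \leq b \leq B).
\end{align}
For $\mu \geq 1$ put $\kappa_{\mu} := 2\mu^{-1/(8\rho)}$. The goal of this section is the following bound for the part of $F$ that comes from planks of height at least $\mu$.

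\begin{prop}\label{lossy}
Let $f$ be a normalized family of depth $B$, let $b \leq B$, and let $\mu \geq 1$. Let $g$ be a family of depth $b$ with
$|g_J| \leq |F_J|1_{|F_J| \geq \mu}$ for all $J \in \I_b$. Then for $0 < \vep \leq 1/2$,
\begin{align*}
\int_{|Mg| > \kappa_{\mu}}|Mg|^{\rho} \lsm_{\vep} p^{-(s - \vep)b}\mu^{-1/2}\Lambda_B\nms{F}_2^2.
\end{align*}
\end{prop}

We first estimate how much these planks can overlap. For $v \geq 0$ define
$$\psi(v) := \min(\mu^{a - 2}v, v^{a/2}).$$
This function is concave and vanishes at $0$, so it is subadditive. It equals $v^{a/2}$ for $v \geq \mu^2$. Since $a < q/r < 2$, we also have
\begin{align}\label{psibound}
\psi(v)^r \leq \mu^{\rho - q}v^{q/2} = \mu^{-1/2}v^{q/2}.
\end{align}

\begin{lemma}\label{hl}
Let $f$, $b$, $\mu$ and $\vep$ be as in Proposition \ref{lossy}, and put $H := \operatorname{Avg}_{I \in \I_b}\psi(|F_I|^2)$. Then
\begin{align*}
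\int (H - \mu^{a - 2})_{+}^{r} \lsm_{\vep} p^{-(s - k - \vep)b}\mu^{-1/2}\Lambda_B\nms{F}_2^2.
\end{align*}
\end{lemma}
\begin{proof}
For $0 \leq j \leq B - b$ and $I \in \I_{b + j}$, let
$$u_I := p^j\psi(p^{-j}|F_I|^2), \qquad H_j := \avg{I \in \I_{b + j}}u_I.$$
Then $H_0 = H$. Since $u_I \leq \mu^{a - 2}|F_I|^2$ and $f$ is normalized, $H_{B - b} \leq \mu^{a - 2}$.

Let $j < B - b$. By Jensen's inequality, \eqref{orth1} and subadditivity,
\begin{align*}
\E_{b + j}u_I \leq p^j\psi\Big(\sum_{I'}p^{-j - 1}|F_{I'}|^2\Big) \leq p^j\sum_{I'}\psi(p^{-j - 1}|F_{I'}|^2) = \avg{I'}u_{I'}.
\end{align*}
Put $\phi_I := u_I - \E_{b + j}u_I$ and $\Phi_j := \operatorname{Avg}_{I \in \I_{b + j}}\phi_I$. We have shown that $H_j \leq \Phi_j + H_{j + 1}$, and so
\begin{align}\label{telescope}
(H - \mu^{a - 2})_{+} \leq \sum_{0 \leq j < B - b}|\Phi_j|.
\end{align}

The test function $u_I$ is $T_I$-invariant, so its Fourier support lies in $\theta_I - \gamma(c)$, where $c \in I$. Subtracting $\E_{b + j}u_I$ removes the frequencies with
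$|\xi_1|_p < p^{-b - j}$. By \eqref{conebox}, $\phi_I$ has Fourier support in $p^{b + j}\Gamma_I$. Also $\nms{\phi_I}_r \leq 2\nms{u_I}_r$.
Lemma \ref{cone}, \eqref{psibound} and \eqref{lambda} now give
\begin{align*}
\nms{\Phi_j}_r^r \lsm_{\vep} p^{-(s - k - \vep)(b + j)}p^{j(r - q/2)}\mu^{-1/2}\Lambda_B\nms{F}_2^2.
\end{align*}
The exponent of $p^j$ here is $r - q/2 - (s - k) + \vep = -3/4 + \vep \leq -1/4$. So the $L^r$ norms of the terms in \eqref{telescope}
are bounded by a convergent geometric series, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lossy}]
We use \eqref{global} with $\kappa = \kappa_{\mu}$. By \eqref{exponents}, $\kappa_{\mu}^a = 2^a\mu^{-1/(8r)} \geq 2\mu^{a - 2}$.
For $I \in \I_i$ with $i \leq b$, the hypothesis on $g$ gives
$$W_I \leq H_I := \avg{J \in \I_b,\, J \subset I}\psi(|F_J|^2).$$
Thus $W_I \leq 2(H_I - \mu^{a - 2})_{+}$ wherever $W_I > \kappa_{\mu}^a$. Rescaling $I$ and applying Lemma \ref{hl}, we obtain
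$$\int_{W_I > \kappa_{\mu}^a}W_I^r \lsm_{\vep} p^{-(s - k - \vep)(b - i)}\mu^{-1/2}\Lambda_B\nms{F_I}_2^2.$$
Insert this in \eqref{global} and use \eqref{orth3}. The powers of $p$ in the $i$th term multiply to $p^{-sb + \vep(b - i)}$, and the factor $2^{-i}$ lets us sum over $i$.
\end{proof}

Because $q$ is subcritical, the proposition bounds $\Lambda_B$ in terms of a small multiple of itself.
\begin{cor}\label{subcritical}
We have $\Lambda_B \lsm 1$, uniformly in $B$.
\end{cor}
\begin{proof}
Let $f$ be a normalized family of depth $B' \leq B$. For $b \leq B'$ and $J \in \I_b$ let $g_J := F_J1_{|F_J| \geq 1}$.
By \eqref{split}, $|F| \leq p^{b/2}(1 + |Mg|)$. Proposition \ref{lossy} with $\mu = 1$ and $\vep = 1/8$ gives
$$|\{|F| > 3p^{b/2}\}| \lsm p^{-(s - 1/8)b}\Lambda_B\nms{F}_2^2.$$
This also holds for $b > B'$, when the set is empty. Since $q/2 = s - 1/4$, for every integer $b_0 \geq 0$ we get
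$$\nms{F}_q^q \leq (3p^{b_0/2})^{q - 2}\nms{F}_2^2 + C\sum_{b \geq b_0}p^{-b/8}\Lambda_B\nms{F}_2^2$$
with $C$ depending only on $k$ and $p$. Choose $b_0$ so that $C\sum_{b \geq b_0}p^{-b/8} \leq 1/2$. As $\Lambda_B$ is finite, it is at most $2(3p^{b_0/2})^{q - 2}$.
\end{proof}

\section{Plank inflation}\label{inflation}
Proposition \ref{lossy} loses a factor $p^{\vep}$ for each level that it crosses. We now show that where $|Mg|$ exceeds $\kappa$ times its trivial bound,
all but the last $O_{\vep}(\log(1/\kappa))$ levels can be crossed with a total loss of $\kappa^{-\vep}$.

\begin{prop}\label{inflate}
For every $\vep > 0$ there is a constant $C_{\vep}$, depending only on $\vep$, $k$ and $p$, with the following property.
Let $g$ be a normalized family of depth $B$ and let $0 < \kappa \leq 1/2$.
Then there is a level $0 \leq b_1 \leq B$ with $p^{B - b_1} \leq \kappa^{-C_{\vep}}$ such that
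\begin{align}\label{inflateeq}
\kappa^{\rho}|\{|Mg| > 4\kappa\}| \lsm_{\vep} \kappa^{-\vep}p^{-sb_1}\avg{I \in \I_{b_1}}\int_{|M_I g| > \kappa}|M_I g|^{\rho}.
\end{align}
\end{prop}

For the rest of this section write $M_I$ for $M_I g$. Call an $I$-plank $T$ \emph{heavy} if $|M_I(T)| > \kappa$.
We begin by showing that heavy planks do not form large clusters.

\begin{lemma}\label{cluster}
If $I \in \I_i$ and $i + n \leq B$, then each coset of $L_I^{-1}D_n$ contains $O(\kappa^{-\rho})$ heavy $I$-planks.
\end{lemma}
\begin{proof}
After rescaling we may take $I = \Z_p$, so that $I$-planks have measure $1$. The family $(M_J)_{J \in \I_n}$ is normalized and has mean $M$.
By \eqref{local}, $\int_{x + D_n}|M|^{\rho} \lsm 1$ for every $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{inflate}]
The set $Z := \{|M| > 4\kappa\}$ is a finite union of cosets of $D_0$. Let $A \geq 2$ be a large constant, depending only on $k$ and $p$,
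which is fixed at the end of the proof. Let $n_0$ be the least integer with $p^{n_0} \geq A\kappa^{-2\rho}$. Put $n_l := k^l n_0$ and $L := \lceil\rho/\vep\rceil$.
Since $\kappa \leq 1/2$, we can choose $C_{\vep}$ so that $p^{10kn_L} \leq \kappa^{-C_{\vep}}$. If $B \leq 10kn_L$, then \eqref{inflateeq} holds with $b_1 = 0$ by Chebyshev's inequality.
So assume that $B > 10kn_L$.

\medskip
\noindent\textbf{Step 1:} We pass to a sparse subset of $Z$.
For $x \in Z$ let $N_l(x) := |Z \cap (x + D_{n_l})|$. By Lemma \ref{cluster},
$$1 \leq N_0(x) \leq \cdots \leq N_L(x) \lsm \kappa^{-\rho}.$$
So for each $x \in Z$ there is an $l < L$ with $N_{l + 1}(x) \lsm \kappa^{-\vep}N_l(x)$. One value of $l$ serves on a subset $Z_0 \subset Z$ of measure at least $|Z|/L$.
Fix this value and put $n := n_l$. In each coset $Q$ of $D_{kn}$ that meets $Z_0$, choose a point $x_Q \in Z_0$. Let
$$Z_1 := \bigcup_Q Z \cap (x_Q + D_n).$$
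Then
\begin{align}\label{sparse}
|Z| \leq L\sum_Q N_{l + 1}(x_Q) \lsm_{\vep} \kappa^{-\vep}|Z_1|.
\end{align}
We take $b_1 := B - 2kn$. This satisfies $b_1 > n$ and $p^{B - b_1} \leq \kappa^{-C_{\vep}}$.

\medskip
\noindent\textbf{Step 2:} We select planks through $Z_1$ and assign them an energy.
If $I = \Z_p$ or $I \in \I_n$, let $\T_I$ be the set of heavy $I$-planks that meet $Z_1$. In particular $\T_{\Z_p}$ consists of all cosets of $D_0$ in $Z_1$.
If $I \in \I_b$ with $n \leq b < b_1$, and $I'$ is a child of $I$, let $\T_{I'}$ be the set of heavy $I'$-planks that contain a member of $\T_I$.
By construction, if $I \subset K$ and both $\T_I$ and $\T_K$ are defined, then every member of $\T_I$ contains a member of $\T_K$. In particular,
\begin{align}\label{count}
\#\T_I \leq |Z_1|.
\end{align}

Let $\Psi(v) := (v - \kappa^2)_{+}^{\rho/2}$ for $v \geq 0$. This function is nondecreasing and convex with $\Psi(0) = 0$, so it is superadditive. For $n \leq b \leq b_1$ define
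$$E(b) := \avg{I \in \I_b}\sum_{T \in \T_I}\Psi(|M_I(T)|^2).$$
The family $(M_I1_{|M_I| > 2\kappa})_{I \in \I_n}$ has a mean whose modulus exceeds $2\kappa$ on $Z$. Applying \eqref{local} to this family gives
$$\kappa^{\rho}|Z \cap (x_Q + D_n)| \lsm \avg{I \in \I_n}\Psi(|M_I(x_Q)|^2).$$
For fixed $I \in \I_n$ the planks $x_Q + T_I$ are distinct, because $T_I \subset D_{kn}$. Those that contribute to the right side are heavy, and so belong to $\T_I$.
Summing over $Q$, we obtain
\begin{align}\label{start}
\kappa^{\rho}|Z_1| \lsm E(n).
\end{align}

\medskip
\noindent\textbf{Step 3:} We compare the energies at consecutive levels.
Let $I \in \I_b$ with $n \leq b < b_1$. Call $T \in \T_I$ \emph{bad} if there are a plank $\widetilde{T} \in \T_I$ and a child $I'$ such that
$T$ and $\widetilde{T}$ lie in the same $I'$-plank but in different cosets of $T_I^+$. Call $T$ \emph{good} otherwise. Let $\beta_I$ be the number of bad planks.

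Let $x_1, \ldots, x_m$ represent the distinct cosets of $T_I^+$ that contain a good plank. By superadditivity, \eqref{orth2} and convexity,
$$\sum_{T \subset x_{\nu} + T_I^+}\Psi(|M_I(T)|^2) \leq \Psi\Big(\avg{I'}|M_{I'}(x_{\nu})|^2\Big) \leq \avg{I'}\Psi(|M_{I'}(x_{\nu})|^2).$$
For each child $I'$, the planks $x_{\nu} + T_{I'}$ are distinct, by the definition of a good plank. Each of them contains a member of $\T_I$.
So each either belongs to $\T_{I'}$, or is not heavy and contributes zero. Finally, a bad plank contributes at most $1$ to the energy, since $|M_I| \leq 1$.
Summing over $\nu$ and averaging over $I$ gives\begin{align}\label{monotone}
E(b) \leq E(b + 1) + \avg{I \in \I_b}\beta_I.
\end{align}

\medskip
\noindent\textbf{Step 4:} We count the bad planks.
For $n \leq b < b_1$ let
$$j = j(b) := \begin{cases} b & \text{if } b \leq 2n,\\ \min(b - n, \lfloor (B - b)/k\rfloor - 1) & \text{if } b > 2n,\end{cases}$$
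and put $i := b - j$. Then $j \geq n$, either $i = 0$ or $i \geq n$, and $i + k(j + 1) \leq B$. Moreover $j(b)$ takes each value at most $k + 2$ times.

Fix $K \in \I_i$. Consider pairs $(I, T)$ where $I \in \I_b$, $I \subset K$, and $T \in \T_I$ is bad. Take $\widetilde{T}$ and $I'$ as in the definition of a bad plank,
and choose $U, \widetilde{U} \in \T_K$ with $U \subset T$ and $\widetilde{U} \subset \widetilde{T}$. Then
$$U - \widetilde{U} \subset T_{I'} \setminus T_I^+ \qquad \text{and} \qquad T_{I'} \subset L_K^{-1}D_{k(j + 1)},$$
where the second inclusion comes from Lemma \ref{rescale} and \eqref{sizes}.
By \eqref{count} there are at most $|Z_1|$ choices for $U$. Given $U$, Lemma \ref{cluster} leaves $O(\kappa^{-\rho})$ choices for the heavy plank $\widetilde{U}$.
Given both, Lemma \ref{roots} applied to any one $y \in U - \widetilde{U}$ leaves at most $k - 1$ choices for $I$. Then $T = U + T_I$ is determined.
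As there are $p^i$ arcs $K$ and $p^b$ arcs $I$,
$$\avg{I \in \I_b}\beta_I \lsm p^{-j(b)}\kappa^{-\rho}|Z_1|.$$
The sum of these bounds over $n \leq b < b_1$ is $\lsm p^{-n}\kappa^{-\rho}|Z_1| \leq A^{-1}\kappa^{\rho}|Z_1|$.

\medskip
Together with \eqref{start} and \eqref{monotone}, this gives
$$\kappa^{\rho}|Z_1| \leq CE(b_1) + CA^{-1}\kappa^{\rho}|Z_1|,$$
where $C \geq 1$ depends only on $k$ and $p$. Take $A := 2C$ and absorb the last term. Since planks at level $b_1$ have measure $p^{sb_1}$,
$$E(b_1) \leq p^{-sb_1}\avg{I \in \I_{b_1}}\int_{|M_I| > \kappa}|M_I|^{\rho}.$$
Now \eqref{inflateeq} follows from \eqref{sparse}.
\end{proof}

\section{The induction}\label{induction}
We prove Theorem \ref{dec} by induction on $k$. For $k = 1$ we have $s = 1$, and the theorem is Chebyshev's inequality.
Let $k \geq 2$. A prime that is admissible in degree $k$ is also admissible in degree $k - 1$, so the results of Section \ref{highlow} are available.

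Let $f$ be a normalized family of depth $B$. In this section $\mu$ runs over $1, 2, 4, \ldots$. Put $C_0 := 1 + 4\sum_{\mu}\kappa_{\mu}$, which is finite.
For $\ld < C_0$ the theorem follows from Chebyshev's inequality. Otherwise choose $b \geq 0$ with
$$C_0p^{b/2} \leq \ld < C_0p^{(b + 1)/2}.$$
We may assume that $b \leq B$, since $|F| \leq p^{B/2}$. Define families of depth $b$ by
$$g_J^{\mu} := F_J1_{\mu \leq |F_J| < 2\mu} \qquad (J \in \I_b).$$
By \eqref{split}, $|F| \leq p^{b/2}(1 + \sum_{\mu}|Mg^{\mu}|)$. Hence
\begin{align}\label{union}
\{|F| > \ld\} \subset \bigcup_{\mu}Z_{\mu}, \qquad Z_{\mu} := \{|Mg^{\mu}| > 4\kappa_{\mu}\}.
\end{align}

Fix $\mu$. Apply Proposition \ref{inflate} to the normalized family $g^{\mu}/(4\mu)$, with $\vep = 1/16$ and $\kappa = \kappa_{\mu}/(4\mu)$.
Note that $\mu^{-2}/2 \leq \kappa \leq 1/2$. We obtain a level $b_1 \leq b$ such that $p^{b - b_1} \lsm \mu^{C_1}$ and
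\begin{align*}
\kappa_{\mu}^{\rho}|Z_{\mu}| \lsm \mu^{1/8}p^{-sb_1}\avg{I \in \I_{b_1}}\int_{|M_I g^{\mu}| > \kappa_{\mu}}|M_I g^{\mu}|^{\rho}.
\end{align*}
Here $C_1 \geq 1$ depends only on $k$ and $p$.

Next rescale each $I \in \I_{b_1}$ and apply Proposition \ref{lossy} with $\vep = 1/(8C_1)$. By Corollary \ref{subcritical},
\begin{align*}
\int_{|M_I g^{\mu}| > \kappa_{\mu}}|M_I g^{\mu}|^{\rho} \lsm p^{-s(b - b_1)}\mu^{1/8}\mu^{-1/2}\nms{F_I}_2^2.
\end{align*}
Combining the last two displays with \eqref{orth3} and $\kappa_{\mu}^{-\rho} \leq \mu^{1/8}$, we find that
$$|Z_{\mu}| \lsm \mu^{-1/8}p^{-sb}\nms{F}_2^2.$$
Summing over $\mu$ in \eqref{union} gives
$$|\{|F| > \ld\}| \lsm p^{-sb}\nms{F}_2^2 \lsm \ld^{-2s}\nms{F}_2^2.$$
This closes the induction and proves Theorem \ref{dec}.

\appendix
\section{The case of Weyl sums}
\subsection{Proof of Theorem \ref{main}}
Let $p$ be the least prime greater than $(2k)^{k(k + 1)}$, so that all constants depend only on $k$. Choose $B$ with $p^{B - 1} < X \leq p^B$.
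Each $J \in \I_B$ contains at most one of the integers $1, \ldots, X$. Fix $\alpha \in \R^k$. If $J$ contains the integer $n$ from this range, put
$$f_J(x) := w_n e(\alpha_1 n + \cdots + \alpha_k n^k)\chi(P_x(n))1_{D_{kB}}(x).$$
For all other $J$ put $f_J := 0$. By \eqref{sizes} and \eqref{adapted}, this is a normalized family of depth $B$. With $\tau(x) := (\{x_j/j!\})_{j = 1}^{k} \in \R^k$, we have
$$F(x) = p^{-B/2}S(\alpha + \tau(x); X)1_{D_{kB}}(x), \qquad \nms{F}_2^2 = p^{-B}|D_{kB}|\sum_{n = 1}^{X}|w_n|^2.$$
Theorem \ref{dec} with $\ld = p^{-B/2}V$ gives
$$\frac{|\{x \in D_{kB} : |S(\alpha + \tau(x); X)| > V\}|}{|D_{kB}|} \lsm \frac{p^{(s - 1)B}}{V^{2s}}\sum_{n = 1}^{X}|w_n|^2.$$
Integrate over $\alpha \in [0, 1]^k$. By Fubini's theorem and periodicity, the left side becomes the measure in \eqref{weak}. Since $p^B < pX$, this proves \eqref{weak}.

As $|S| \leq X$, it follows that
$$\int_{[0, 1]^k}|S|^{2s} \leq X^s + 2s\int_{X^{1/2}}^{X}V^{2s - 1}|\{|S| > V\}|\, dV \lsm X^s\log X,$$
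which gives \eqref{logbound}.

\subsection{Proof of Theorem \ref{metric}}
Shifting $n$ by an integer changes $\alpha$ by a measure preserving automorphism of $\R^k/\Z^k$ and multiplies the sum by a unimodular factor.
So by \eqref{weak}, the sum over any $Y$ consecutive integers exceeds $\ld Y^{1/2}$ in modulus on a set of measure $O(\ld^{-2s})$. (For $Y = 1$ this is trivial.)

If $X \leq 2^m$, then $(0, X]$ is a disjoint union of dyadic subintervals of $(0, 2^m]$, with at most one of each length $2^{m - j}$.
Suppose that $|S(\alpha; X)| > \ld 2^{m/2}$. Then for some $j$, the sum over one of the $2^j$ dyadic intervals of length $2^{m - j}$ exceeds
$(1 - 2^{-1/4})\ld 2^{m/2 - j/4}$ in modulus. Since $s \geq 3$,
$$|\{\alpha \in [0, 1]^k : \max_{X \leq 2^m}|S(\alpha; X)| > \ld 2^{m/2}\}| \lsm \sum_{j \geq 0}2^j(\ld 2^{j/4})^{-2s} \lsm \ld^{-2s}.$$
Take $\ld = \eta\,\omega((m - 1)\log 2)$ with $\eta > 0$. The resulting bounds are summable in $m \geq 1$ because $\omega$ is nondecreasing and $\sum_m\omega(m)^{-2s}$ converges.
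By the Borel--Cantelli lemma, for almost every $\alpha$ we have $|S(\alpha; X)| \leq \eta(2X)^{1/2}\omega(\log X)$ for all large $X$.
Letting $\eta$ tend to $0$ along a sequence proves the theorem.

\end{document}
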